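\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dx}{\,dx}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Gradient continuity under an Osgood condition]{Gradient continuity for degenerate elliptic equations under an Osgood condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Lipschitz solutions to
\[
-\dive DF(Du)=f(x)
\]
are continuously differentiable in every dimension when $f\in L^q$, $q>n$, and the ellipticity ratio $K(t)$ of the convex function $F$ at gradient scale $t$ grows more slowly than any power and satisfies $\int_0 \frac{dt}{t\sqrt{K(t)}}=\infty$. No assumption is made on the set where $F$ degenerates. The integral condition is optimal for the strong maximum principle for derivatives of solutions.
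\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Lipschitz solutions to the equation
\begin{equation}\label{eq:main}
-\dive DF(Du)=f(x)\quad\text{in }B_1\subset\R^n,
\end{equation}
where $F\in C^1(\R^n)$ is convex and $f\in L^q(B_1)$ with $q>n\ge2$. They are the Lipschitz minimizers of $\int F(Du)-fu\dx$. We show that their gradient is continuous provided that the ellipticity of $F$ deteriorates slowly enough at small scales, regardless of where this happens.

If $D^2F$ lies between two positive multiples of the identity, then $Du$ is H\"older continuous by the theorem of De Giorgi and Nash \cite{DG,Nash}. It is a long-standing problem to find out how far this hypothesis can be relaxed without losing the continuity of $Du$, see the survey \cite{M2}. Much is known in the plane. De Silva and Savin \cite{DS}, Lacombe and Lamy \cite{LL} and, recently, Lamy and Tione \cite{LT} obtained $C^1$-regularity under successively weaker conditions on the \emph{degeneracy set}, that is, the set of gradients near which uniform ellipticity fails. Their arguments depend on two-dimensional topology.

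For $n\geq3$ the picture is far less complete. Colombo and Figalli \cite{CF} proved that $Du$ is continuous outside a convex set containing the degeneracy set. Mooney \cite{M1} proved $C^1$-regularity when the degeneracy set is finite and lies in a two-dimensional plane. He also found a strictly convex $F$ on $\R^4$ with a Lipschitz minimizer that is not $C^1$, so some quantitative hypothesis is unavoidable. The positive results that we know of in higher dimensions either require uniform ellipticity outside a special set or use a particular structure of $F$. They leave open whether the De Giorgi--Nash theorem survives a loss of uniform ellipticity that is small but otherwise arbitrary. For example, they do not decide whether minimizers are $C^1$ when $F$ is uniformly convex and $DF$ is log-Lipschitz instead of Lipschitz.

We answer this question affirmatively. Let $K:(0,1]\to[1,\infty)$ be non-increasing. We call $F$ \emph{$K$-elliptic} in a set $U\subset\R^n$ if for every $t\in(0,1]$ there are numbers $0<\lambda\le1\le\Lambda$ with $\Lambda/\lambda\le K(t)$ such that
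\begin{equation}\label{eq:elliptic}
\lambda|\xi-\zeta|^2\le\langle DF(\xi)-DF(\zeta),\xi-\zeta\rangle\le\Lambda|\xi-\zeta|^2
\end{equation}
for all $\xi,\zeta\in U$ with $|\xi-\zeta|\ge t$. Uniform ellipticity corresponds to a bounded $K$. We always assume the mild growth condition
\begin{equation}\label{eq:slow}
\sup_{0<t\le1}t^{\varepsilon}K(t)<\infty\quad\text{for every }\varepsilon>0.
\end{equation}
The essential hypothesis is the Osgood condition
\begin{equation}\label{eq:osgood}
\int_0^1\frac{dt}{t\sqrt{K(t)}}=\infty.
\end{equation}

\begin{thm}\label{thm:main}
Let $K$ satisfy \eqref{eq:slow} and \eqref{eq:osgood}, and let $F$ be $K$-elliptic in $\overline B_{M+1}$. Let $u$ be a weak solution to \eqref{eq:main} with $|Du|\le M$. Then $u\in C^1(B_1)$, and $Du$ has a modulus of continuity in $B_{1/2}$ that depends only on $n$, $q$, $M$, $K$ and $\|f\|_{L^q(B_1)}$.

If $K(t)\le L\log^2(e/t)$, then
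\[
|Du(x)-Du(y)|\le C\Big(\log\frac{e}{|x-y|}\Big)^{-\alpha}\quad\text{for all }x,y\in B_{1/2},
\]
where $\alpha=\alpha(n,q,M,L)>0$ and $C=C(n,q,M,L,\|f\|_{L^q(B_1)})$.
\end{thm}

The theorem covers every uniformly convex $F$ whose gradient has the modulus of continuity $Ct\log^2(e/t)$, in particular the log-Lipschitz case. It also covers integrands whose Hessian is neither bounded above nor bounded away from zero in any open set, so that the degeneracy set is all of $\R^n$. Such an integrand is given in Appendix \ref{app:example}.

The heart of the matter is a quantitative strong maximum principle for the directional derivatives of $u$. For this principle, condition \eqref{eq:osgood} cannot be weakened.

\begin{thm}\label{thm:smp}
Let $K$ satisfy \eqref{eq:slow}.
\begin{enumerate}
\item[(i)] Suppose that \eqref{eq:osgood} holds and that $F$ is $K$-elliptic in $\overline B_{M+1}$. Let $u$ be a weak solution to $\dive DF(Du)=0$ in a domain $\Omega$ with $|Du|\le M$. If a directional derivative of $u$ attains its maximum in $\Omega$, then it is constant.
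\item[(ii)] Suppose that \eqref{eq:osgood} fails. Then there are a uniformly convex $F$, which is $CK$-elliptic in $\R^n$ for some $C\ge1$, and a Lipschitz solution to $\dive DF(Du)=0$ in a domain, such that $\partial_1u\ge0$, $\partial_1u\not\equiv0$ and $\partial_1u$ vanishes in a non-empty open set.
\end{enumerate}
\end{thm}

The optimality in Theorem \ref{thm:smp} refers to the strong maximum principle only. We do not claim that solutions can fail to be $C^1$ whenever \eqref{eq:osgood} fails.

Theorem \ref{thm:main} follows from an improvement of oscillation for $\partial_eu$, where $e$ is any unit vector. We prove it by De Giorgi's method of level sets, applied to $v=\sup\partial_eu-\partial_eu$. Two obstacles have to be overcome.

First, $v$ does not solve a usable linear equation, since \eqref{eq:elliptic} gives no pointwise bounds on $D^2F$. We therefore study each level $v\approx l$ by means of its own difference quotient, whose step $h$ is a power of $l$. Up to a negligible error, this quotient solves an equation with ellipticity ratio $K(h^2)$. It is also so close to $v$ in $L^2$ that the two have essentially the same level sets at height $l$.

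Second, the usual Caccioppoli inequality at height $l$ involves the measure of the whole set $\{v<l\}$. This is too wasteful to reach \eqref{eq:osgood}. We use a test function with a square root singularity, for which only the levels comparable to $l$ contribute. The resulting estimates can be summed over all dyadic levels with the weights $K^{-1/2}$. The outcome is a single inequality of De Giorgi type in which the distance between two levels is measured by the integral in \eqref{eq:osgood}.

The square root in \eqref{eq:osgood} is the one that appears in the Harnack constant $\exp(C\sqrt K)$ of Bombieri and Giusti \cite{BG} for linear equations with a constant ellipticity ratio $K$. Guerra \cite{Gu} recently showed that the corresponding H\"older exponent is sharp for $n\ge3$, and he disproved a continuity conjecture of De Giorgi for linear equations with an unbounded ellipticity ratio. Integral conditions for the strong maximum principle are classical for equations with absorption terms, see V\'azquez \cite{V}, and our barrier in Appendix \ref{app:smp} is of the type used there. We also mention the recent work of Guan, Liang, Wang and Zhou \cite{GLWZ}, who prove gradient continuity in all dimensions for orthotropic equations $\sum_i\partial_iG_i(\partial_iu)=0$ with $G_i\in C^1$ and $G_i'>0$ away from the origin.

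Section \ref{sec:prelim} fixes the notation and records a consequence of $K$-ellipticity. Energy estimates for difference quotients are derived in Section \ref{sec:energy}, and the improvement of oscillation in Section \ref{sec:osc}. In Section \ref{sec:proof} we deduce Theorem \ref{thm:main} and Theorem \ref{thm:smp}(i). The two appendices contain the examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $B_r(x)$ for the open ball with center $x$ and radius $r$, and $B_r=B_r(0)$. The Lebesgue measure of a set $A$ is $|A|$, and $s_+=\max(s,0)$. Inequalities involving $Du$ are meant almost everywhere, and suprema and oscillations are essential ones.

Given $K$, we set
\begin{equation}\label{eq:theta}
\tilde K(s):=K(s^{24})\quad\text{and}\quad\Theta(k,l):=\int_k^l\frac{ds}{s\sqrt{\tilde K(s)}}\quad\text{for }0<k<l\le1.
\end{equation}
If $K$ satisfies \eqref{eq:slow}, then so does $\tilde K$. The substitution $t=s^{24}$ shows that under \eqref{eq:osgood} we have $\Theta(k,l)\to\infty$ as $k\to0$, for every fixed $l$.

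\subsection{Weak solutions}

\begin{defn}
A Lipschitz function $u$ is a \emph{weak solution} to $-\dive DF(Du)=f$ in $\Omega$ if
\[
\int_\Omega\langle DF(Du),D\varphi\rangle\dx=\int_\Omega f\varphi\dx
\]
for all Lipschitz functions $\varphi$ with compact support in $\Omega$.
\end{defn}

If $u$ is a weak solution in $B_{2\rho}(x_0)$, then $\rho^{-1}u(x_0+\rho x)$ is a weak solution in $B_2$ with the same $F$ and the same gradient bound. Its right-hand side $\rho f(x_0+\rho x)$ has the norm $\rho^{1-n/q}\|f\|_{L^q(B_{2\rho}(x_0))}$ in $L^q(B_2)$.

We use \eqref{eq:elliptic} only through the following lemma. The second inequality is an approximate form of the co-coercivity of gradients of convex functions. It is the reason why $\sqrt K$ rather than $K$ appears in \eqref{eq:osgood}.

\begin{lem}\label{lem:pointwise}
Let $t\in(0,1]$ and suppose that \eqref{eq:elliptic} holds with $U=\overline B_{M+1}$. For $\xi,\zeta\in\overline B_M$, set $G:=DF(\xi)-DF(\zeta)$ and $P:=\langle G,\xi-\zeta\rangle\ge0$. Then
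\[
|\xi-\zeta|\le\sqrt{P/\lambda}+t\quad\text{and}\quad|G|\le C(M)\big(\sqrt{\Lambda P}+\Lambda t\big).
\]
\end{lem}

\begin{proof}
The first inequality is immediate from \eqref{eq:elliptic}. For the second, observe that
\begin{equation}\label{eq:upper}
\langle DF(\xi)-DF(\xi-z),z\rangle\le\Lambda(|z|^2+t^2)\quad\text{whenever }\xi-z\in\overline B_{M+1}.
\end{equation}
For $|z|\ge t$ this is \eqref{eq:elliptic}. For $0<|z|<t$, the function $s\mapsto\langle DF(\xi)-DF(\xi-sz),z\rangle$ is non-decreasing, and its value at $s=t/|z|$ is at most $\Lambda t|z|$. The choice $z=\xi-\zeta$ in \eqref{eq:upper} gives $P\le\Lambda(4M^2+1)$.

Now let $|z|\le1$. By convexity,
\[
F(\zeta)+\langle DF(\zeta),\xi-z-\zeta\rangle\le F(\xi-z)\le F(\xi)-\langle DF(\xi-z),z\rangle
\]
and $F(\xi)-F(\zeta)\le\langle DF(\xi),\xi-\zeta\rangle$. Hence $\langle DF(\xi-z)-DF(\zeta),z\rangle\le P$. Adding \eqref{eq:upper} and taking $z$ in the direction of $G$, we get
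\[
|G|\le\frac{P+\Lambda t^2}{\varrho}+\Lambda\varrho\quad\text{for all }\varrho\in(0,1].
\]
It remains to choose $\varrho^2=(P+\Lambda t^2)/(\Lambda(4M^2+2))\le1$.
\end{proof}

\section{Energy estimates for difference quotients}\label{sec:energy}

In this section and the next, $K$ satisfies \eqref{eq:slow}, $F$ is $K$-elliptic in $\overline B_{M+1}$, and $u$ is a weak solution to
\begin{equation}\label{eq:B2}
-\dive DF(Du)=f\quad\text{in }B_2,\qquad|Du|\le M.
\end{equation}
We abbreviate $\|f\|:=\|f\|_{L^q(B_2)}$ and fix a unit vector $e$. In this section, $C$ denotes constants that depend only on $n$, $q$, $M$ and $K$.

For $0<h\le1/4$ and $x\in B_{3/2}$, define
\[
u^h(x):=\frac{u(x+he)-u(x)}h,\qquad f_h(x):=\frac1h\int_0^hf(x+se)\,ds,
\]
and
\[
X:=Du^h,\qquad Z:=\frac{DF(Du(\cdot+he))-DF(Du)}h,\qquad E:=\langle Z,X\rangle\ge0.
\]
Then $u^h$ is Lipschitz, $|u^h|\le M$ and $\|f_h\|_{L^q(B_{3/2})}\le\|f\|$. Moreover,
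\begin{equation}\label{eq:average}
u^h(x)=\frac1h\int_0^h\partial_eu(x+se)\,ds\quad\text{for almost every }x\in B_{3/2}.
\end{equation}
Subtracting \eqref{eq:B2} from its translate, we find that
\begin{equation}\label{eq:quotient}
\int\langle Z,D\varphi\rangle\dx=-\int f_h\,\partial_e\varphi\dx
\end{equation}
for all Lipschitz $\varphi$ with compact support in $B_{3/2}$. If $t\in(0,1]$ and $\lambda,\Lambda$ are the corresponding numbers in \eqref{eq:elliptic}, then Lemma \ref{lem:pointwise} yields
\begin{equation}\label{eq:XZ}
|X|\le\sqrt{E/\lambda}+\frac th\quad\text{and}\quad|Z|\le C\Big(\sqrt{\Lambda E}+\Lambda\frac th\Big).
\end{equation}
Note that each of $\Lambda$, $1/\lambda$ and $\Lambda/\lambda$ is at most $K(t)$.

We begin by estimating the distance from $u^h$ to $\partial_eu$.

\begin{lem}\label{lem:close}
If $\|f\|\le1$ and $0<h\le1/4$, then
\[
\|u^h-\partial_eu\|_{L^2(B_1)}\le Ch^{1/2}.
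\]
\end{lem}

\begin{proof}
Let $\eta\in C_0^\infty(B_{3/2})$ be a cut-off function that equals one in $B_1$. We take $\varphi=u^h\eta^2$ in \eqref{eq:quotient} and use \eqref{eq:XZ} with $t=h$. By Young's inequality,
\begin{align*}
\int E\eta^2\dx&\le C\int(|Z|+|f_h|)\eta\dx+\int|f_h||X|\eta^2\dx\\
&\le\frac12\int E\eta^2\dx+C\Big(\Lambda+\frac1\lambda\Big).
\end{align*}
Another application of \eqref{eq:XZ} gives $\|X\|_{L^2(B_1)}\le CK(h)$. In view of \eqref{eq:slow}, this means that
\[
\|Du(\cdot+he)-Du\|_{L^2(B_1)}\le ChK(h)\le Ch^{1/2}.
\]
The same holds with any $s\in(0,h]$ in place of $h$, so the claim follows from \eqref{eq:average} and Minkowski's inequality.
\end{proof}

Suppose now that $m\in\R$ and $\omega\in(0,1]$ are such that
\begin{equation}\label{eq:v}
v:=m-\partial_eu\ge\omega\quad\text{in }B_2.
\end{equation}
By \eqref{eq:average}, the Lipschitz function $v_h:=m-u^h$ satisfies $v_h\ge\omega$ in $B_{3/2}$. The number $\omega$ serves only to control the terms that contain $f$, and no constant will depend on $\omega$ or $m$. The important feature of the next estimate is the weight $\sqrt{v_h/l}$, which is small where $v_h$ is much smaller than $l$.

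\begin{lem}[Caccioppoli inequality]\label{lem:cacc}
Assume \eqref{eq:v} and $\|f\|\le\omega$. Let $\omega\le l\le1$, $0<h\le\min(l,1/4)$ and $1/2\le r<R\le1$. Denote $A:=B_R\cap\{v_h<l\}$. Then
\begin{align*}
\frac1{l^2}\int_{A\cap B_r}|Dv_h|^2\dx\le{}&\frac{CK(h^2)}{(R-r)^2}\Big(\int_A\sqrt{\frac{v_h}l}\dx+\frac hl\Big)\\
&+CK(h^2)^2\,\frac{\|f\|^2}{\omega^2}\,|A|^{1-\frac2q}.
\end{align*}
\end{lem}

\begin{proof}
Set $d:=R-r$ and $w:=v_h/l$. Let $\eta\in C_0^\infty(B_R)$ satisfy $0\le\eta\le1$, $\eta=1$ in $B_r$ and $|D\eta|\le2/d$. The function $\varphi:=(1-\sqrt w)_+\eta^2$ is Lipschitz because $w\ge\omega$. Its gradient vanishes almost everywhere outside $A$, and in $A$ we have
\[
D\varphi=\frac{X\eta^2}{2l\sqrt w}+2(1-\sqrt w)\eta D\eta.
\]
Denote $I:=\int_A\frac{E\eta^2}{l\sqrt w}\dx<\infty$. Then \eqref{eq:quotient} gives
\[
I\le4\int_A(|Z|+|f_h|)\eta|D\eta|\dx+\int_A\frac{|f_h||X|\eta^2}{l\sqrt w}\dx.
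\]
We use \eqref{eq:XZ} with $t=h^2$ and observe that $l\sqrt w=\sqrt{lv_h}\ge\omega$. By Young's inequality,
\begin{align*}
4\int_A|Z|\eta|D\eta|\dx&\le\frac I4+\frac{C\Lambda l}{d^2}\int_A\sqrt w\dx+\frac{C\Lambda h}d,\\
4\int_A|f_h|\eta|D\eta|\dx&\le\frac{Cl}{d^2}\int_A\sqrt w\dx+\frac C\omega\int_Af_h^2\dx,\\
\int_A\frac{|f_h||X|\eta^2}{l\sqrt w}\dx&\le\frac I4+\frac1{\lambda\omega}\int_Af_h^2\dx+\frac h\omega\int_A|f_h|\dx.
\end{align*}
The last term is at most $Ch$ since $\|f\|\le\omega$. Thus, by H\"older's inequality,
\[
I\le\frac{C\Lambda l}{d^2}\Big(\int_A\sqrt w\dx+\frac hl\Big)+\frac C{\lambda\omega}\|f\|^2|A|^{1-\frac2q}.
\]
On the other hand, $w<1$ in $A$ and $|Dv_h|=|X|$, so \eqref{eq:XZ} implies
\[
\frac1{l^2}\int_{A\cap B_r}|Dv_h|^2\dx\le\frac{2I}{\lambda l}+\frac{Ch^2}{l^2}.
\]
We combine the last two displays and use $h\le l$ and $\omega\le l$ to conclude.
\end{proof}

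\section{Improvement of oscillation}\label{sec:osc}

\subsection{Level set estimates}

Let $0<\omega<\delta\le1$ and $\mu>0$. In this subsection we assume \eqref{eq:v} together with
\begin{equation}\label{eq:standing}
\|f\|\le\omega^3\quad\text{and}\quad|B_{1/2}\cap\{v\ge\delta\}|\ge\mu.
\end{equation}
From now on the constants $C$ may also depend on $\mu$. They do not depend on $m$, $\omega$ or $\delta$.

We first compare two levels that differ at most by a factor of two. The step of the difference quotient is chosen according to the levels, and it does not appear in the final inequality.

\begin{lem}\label{lem:band}
Let $\omega\le k<l\le\delta$ with $l\le2k$, let $1/2\le r<R\le1$, and let
\[
0<\tau\le\min\Big(R-r,\frac{l-k}l\Big).
\]
Denote $Y:=|B_R\cap\{v<l\}|$. Then
\[
\Theta(k,l)\,|B_r\cap\{v\le k\}|^{1-\frac1n}\le\frac{C\tilde K(\tau)}{R-r}\Big(\int_{B_R\cap\{v<l\}}\sqrt{\frac vl}\dx+l\,(Y+\tau)^{1-\frac1q}\Big).
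\]
\end{lem}

\begin{proof}
We set
\[
h:=(\tau l)^6,\qquad k':=k+\frac{l-k}3,\qquad l':=l-\frac{l-k}3
\]
and
\[
H:=\int_{B_R\cap\{v<l\}}\sqrt{\frac vl}\dx+\tau l.
\]
Observe that $H\le Y+\tau$. Since $\tau\le1/2$ and $l'\ge l/2$, we also have $h\le\min(l',1/4)$ and $h/l'\le2\tau l$.

\textbf{Step 1:} We compare the level sets of $v$ and $v_h$. Let
\[
S:=\Big\{x\in B_1:|v_h(x)-v(x)|\ge\frac{l-k}3\Big\}.
\]
Since $l-k\ge\tau l$, Lemma \ref{lem:close} and the inequalities of Chebyshev and H\"older give
\begin{equation}\label{eq:S}
|S|\le\frac{Ch}{(\tau l)^2}=C(\tau l)^4\quad\text{and}\quad\int_{B_1}\sqrt{\frac{|v_h-v|}l}\dx\le\frac{Ch^{1/4}}{\sqrt l}\le C\tau l.
\end{equation}
Let $A:=B_R\cap\{v_h<l'\}$. In $A\setminus S$ we have $v<l$ and
\[
\sqrt{v_h/l'}\le\sqrt2\,\Big(\sqrt{v/l}+\sqrt{|v_h-v|/l}\Big),
\]
while in $A\cap S$ we have $v_h/l'<1$. Hence \eqref{eq:S} implies
\begin{equation}\label{eq:A}
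\int_A\sqrt{\frac{v_h}{l'}}\dx\le CH\quad\text{and}\quad|A|\le C(Y+\tau).
\end{equation}
Lemma \ref{lem:cacc} at the level $l'$ now yields
\begin{equation}\label{eq:energy}
\frac1{l^2}\int_{A\cap B_r}|Dv_h|^2\dx\le\frac{CK(h^2)}{(R-r)^2}H+CK(h^2)^2\omega^4(Y+\tau)^{1-\frac2q}.
\end{equation}

\textbf{Step 2:} We claim that
\begin{equation}\label{eq:iso}
\frac{l-k}l\,|B_r\cap\{v\le k\}|^{1-\frac1n}\le\frac{C\sqrt{K(h^2)}}{R-r}H+CK(h^2)\,\omega^2(Y+\tau)^{1-\frac1q}.
\end{equation}
If $|S|>\mu/2$, then $H\ge\tau l\ge1/C$ by \eqref{eq:S}, and there is nothing to prove. Suppose therefore that $|S|\le\mu/2$ and define
\[
z:=\min\big((l'-v_h)_+,\,l'-k'\big).
\]
Then $z=0$ in $B_r\cap\{v\ge l\}\setminus S$, and this set has measure at least $\mu/2$ by \eqref{eq:standing}. Moreover, $z=(l-k)/3$ in $B_r\cap\{v\le k\}\setminus S$. The Sobolev--Poincar\'e inequality thus gives
\[
(l-k)\,|B_r\cap\{v\le k\}\setminus S|^{1-\frac1n}\le C\|z\|_{L^{\frac n{n-1}}(B_r)}\le C\int_{B_r}|Dz|\dx.
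\]
In $B_r$, the gradient of $z$ vanishes almost everywhere outside the set $B_r\cap\{k'<v_h<l'\}$. In that set $v_h/l'\ge1/2$, so its measure is at most $CH$ by \eqref{eq:A}. Consequently
\[
\int_{B_r}|Dz|\dx\le CH^{1/2}\Big(\int_{A\cap B_r}|Dv_h|^2\dx\Big)^{1/2}.
\]
We insert \eqref{eq:energy}, and use $H\le Y+\tau$ in the term that contains $\omega$. Since also $|S|^{1-\frac1n}\le C(\tau l)^2\le CH$, we arrive at \eqref{eq:iso}.

\textbf{Step 3:} We have $h^2=(\tau l)^{12}\ge\min(\tau,l)^{24}$, and therefore
\[
K(h^2)\le\tilde K(\tau)\tilde K(l).
\]
Because $\tilde K$ is non-increasing and $l\le2k$,
\[
\Theta(k,l)\le\frac{2(l-k)}{l\sqrt{\tilde K(l)}}.
\]
Dividing \eqref{eq:iso} by $\sqrt{\tilde K(l)}$, we thus obtain
\[
\Theta(k,l)\,|B_r\cap\{v\le k\}|^{1-\frac1n}\le\frac{C\tilde K(\tau)}{R-r}\Big(H+\sqrt{\tilde K(l)}\,\omega^2(Y+\tau)^{1-\frac1q}\Big).
\]
By \eqref{eq:slow} we have $\sqrt{\tilde K(l)}\,\omega^2\le C\omega^2/l\le Cl$. Finally, the term $\tau l$ in $H$ is at most $l(Y+\tau)^{1-\frac1q}$.
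\end{proof}

Thanks to the weight $\sqrt{v/l}$, these estimates can be summed over any number of levels without a loss in the constant.

\begin{lem}\label{lem:degiorgi}
Let $\omega\le k<l\le\delta$, let $1/2\le r<R\le1$, and let
\[
0<\tau\le\min\Big(R-r,\frac{l-k}l,\frac14\Big).
\]
Then
\[
\Theta(k,l)\,|B_r\cap\{v\le k\}|^{1-\frac1n}\le\frac{C\tilde K(\tau)}{R-r}\big(|B_R\cap\{v<l\}|+\tau\big)^{1-\frac1q}.
\]
\end{lem}

\begin{proof}
Let $Y:=|B_R\cap\{v<l\}|$ and note that $Y\le C(Y+\tau)^{1-\frac1q}$. If $l\le2k$, the claim is therefore contained in Lemma \ref{lem:band}.

Otherwise, let $J\ge2$ be the smallest integer with $2^J\ge l/k$. We set
\[
\varrho:=(l/k)^{1/J}\in(\sqrt2,2]\quad\text{and}\quad l_i:=l\varrho^{-i},\quad i=0,\dots,J.
\]
Since $1-1/\varrho>1/4\ge\tau$, Lemma \ref{lem:band} applies to each pair of levels $l_{i+1}<l_i$. We have $\{v\le k\}\subset\{v\le l_{i+1}\}$ and $\{v<l_i\}\subset\{v<l\}$, and the numbers $\Theta(l_{i+1},l_i)$ add up to $\Theta(k,l)$. Summing over $i=0,\dots,J-1$ hence gives
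\[
\Theta(k,l)\,|B_r\cap\{v\le k\}|^{1-\frac1n}\le\frac{C\tilde K(\tau)}{R-r}\Big(\int_{B_R\cap\{v<l\}}\sum_{i:\,l_i>v}\sqrt{\frac v{l_i}}\dx+(Y+\tau)^{1-\frac1q}\sum_il_i\Big).
\]
The first sum on the right is at most $\sum_{j\ge0}\varrho^{-j/2}$ and the second is at most $\sum_{j\ge0}\varrho^{-j}$. Both are bounded by an absolute constant.
\end{proof}

\subsection{Improvement of oscillation for a directional derivative}

The Osgood condition is used only at this point. It provides an arbitrarily long range of levels, when their distance is measured by $\Theta$.

\begin{thm}[Improvement of oscillation]\label{thm:osc}
Suppose that $K$ also satisfies \eqref{eq:osgood}. For every $\mu>0$ there is $T=T(n,q,M,K,\mu)\ge1$ with the following property. Let $\delta\in(0,1]$ and define $\omega\in(0,\delta/2)$ by
\begin{equation}\label{eq:omega}
\Theta(2\omega,\delta)=2T.
\end{equation}
Let $u$ be a weak solution to \eqref{eq:B2} with $\|f\|\le\omega^3$, and let $e$ be a unit vector and $m_0\in\R$. If
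\[
\partial_eu\le m_0\ \text{ in }B_2\quad\text{and}\quad|B_{1/2}\cap\{\partial_eu\le m_0-\delta\}|\ge\mu,
\]
then
\[
\partial_eu\le m_0-\omega\quad\text{in }B_{1/2}.
\]
\end{thm}

\begin{proof}
Let $T\ge1$, to be fixed below. By \eqref{eq:osgood}, equation \eqref{eq:omega} has a unique solution. The function $v:=m_0+\omega-\partial_eu$ satisfies \eqref{eq:v} and \eqref{eq:standing}.

Since $q>n$, we can define $\varepsilon>0$ and $b\ge2$ by
\[
2\varepsilon:=\frac1n-\frac1q\quad\text{and}\quad b^{\varepsilon}:=4.
\]
For $j=0,1,\dots$, set
\[
r_j:=\frac12+2^{-j-1}\quad\text{and}\quad\tau_j:=\frac14b^{-j}.
\]
Define decreasing levels by
\[
l_0:=\delta\quad\text{and}\quad\Theta(l_{j+1},l_j)=2^{-j}T.
\]
Then $l_j\to2\omega$ by \eqref{eq:omega}. As $\tilde K\ge1$, we have $\log(l_j/l_{j+1})\ge2^{-j}$. It follows that
\[
\frac{l_j-l_{j+1}}{l_j}\ge2^{-j-1}\ge\tau_j\quad\text{and}\quad r_j-r_{j+1}=2^{-j-2}\ge\tau_j.
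\]
Thus Lemma \ref{lem:degiorgi} is applicable with $k=l_{j+1}$, $l=l_j$, $r=r_{j+1}$, $R=r_j$ and $\tau=\tau_j$.

We show by induction that, for a suitable $T$,
\begin{equation}\label{eq:induction}
Y_j:=|B_{r_j}\cap\{v<l_j\}|\le|B_1|b^{-j}\quad\text{for all }j\ge0.
\end{equation}
The case $j=0$ is trivial. Suppose that \eqref{eq:induction} holds for some $j$. By \eqref{eq:slow} we have $\tilde K(\tau_j)\le Cb^{\varepsilon j}$, and so Lemma \ref{lem:degiorgi} gives
\[
Y_{j+1}^{1-\frac1n}\le\frac CT\,4^j\,b^{\varepsilon j}\,b^{-j(1-\frac1q)}=\frac CT\,b^{-j(1-\frac1n)}.
\]
The constant $C$ depends only on $n$, $q$, $M$, $K$ and $\mu$. We may therefore fix $T$ so large that $(C/T)^{\frac n{n-1}}\le|B_1|/b$. This gives \eqref{eq:induction} for $j+1$.

Letting $j\to\infty$ in \eqref{eq:induction}, we obtain $v\ge2\omega$ almost everywhere in $B_{1/2}$, which is the claim.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

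\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\delta\in(0,1]$, and let $\omega$ be given by Theorem \ref{thm:osc} with $\mu:=|B_{1/2}|/2$. Set
\[
\rho_0:=\min\bigg(\frac14,\Big(\frac{\omega^3}{1+\|f\|_{L^q(B_1)}}\Big)^{\frac q{q-n}}\bigg).
\]
Let $x_0\in\overline B_{1/2}$, let $e$ be a unit vector and let $0<\rho\le\rho_0$. We claim that
\begin{equation}\label{eq:decay}
\osc_{B_{2\rho}(x_0)}\partial_eu\ge2\delta\quad\text{implies}\quad\osc_{B_{\rho/2}(x_0)}\partial_eu\le\osc_{B_{2\rho}(x_0)}\partial_eu-\omega.
\end{equation}
Indeed, let $m_+$ and $m_-$ be the supremum and the infimum of $\partial_eu$ in $B_{2\rho}(x_0)$. After replacing $e$ by $-e$ if necessary, we may assume that
\[
\partial_eu\le\frac{m_++m_-}2\le m_+-\delta
\]
in at least half of $B_{\rho/2}(x_0)$. By the choice of $\rho_0$, Theorem \ref{thm:osc} applies to $\rho^{-1}u(x_0+\rho x)$ with $m_0=m_+$. It gives $\partial_eu\le m_+-\omega$ in $B_{\rho/2}(x_0)$, and \eqref{eq:decay} follows.

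The oscillation of $\partial_eu$ is at most $2M$. Hence, applying \eqref{eq:decay} with $\rho=4^{-j}\rho_0$ for $j=0,1,\dots$, we see that
\begin{equation}\label{eq:modulus}
\osc_{B_{\rho(\delta)}(x_0)}\partial_eu\le2\delta,\quad\text{where }\rho(\delta):=4^{-\lceil2M/\omega\rceil}\rho_0.
\end{equation}
The radius $\rho(\delta)$ depends only on $\delta$, $n$, $q$, $M$, $K$ and $\|f\|_{L^q(B_1)}$. Since $\delta$, $x_0$ and $e$ were arbitrary, $Du$ has a continuous representative in $B_{1/2}$ with a modulus of continuity as claimed. By translation and scaling, $u\in C^1(B_1)$.

Suppose finally that $K(t)\le L\log^2(e/t)$. Since $K$-ellipticity is preserved when $K$ is increased, we may assume that equality holds. Then $\sqrt{\tilde K(s)}\le24\sqrt L\log(e/s)$, and \eqref{eq:omega} gives
\[
2T\ge\frac1{24\sqrt L}\log\bigg(\frac{\log\big(e/(2\omega)\big)}{\log(e/\delta)}\bigg).
\]
Hence $\omega\ge(\delta/e)^N$, where $N:=\exp(48T\sqrt L)$ depends only on $n$, $q$, $M$ and $L$. Consequently $\rho(\delta)\ge\exp(-C\delta^{-N})$, with $C$ depending also on $\|f\|_{L^q(B_1)}$. Now \eqref{eq:modulus} implies the stated estimate with $\alpha=1/N$.
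\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smp}\textup{(i)}]
By Theorem \ref{thm:main} the derivative $\partial_eu$ is continuous. Suppose that it attains its maximum $m_0$ at $x_0$, and take $B_{2\rho}(x_0)\subset\Omega$. If $\partial_eu\not\equiv m_0$ in $B_{\rho/2}(x_0)$, then for some $\delta\in(0,1]$ we have $\partial_eu\le m_0-\delta$ in a subset of $B_{\rho/2}(x_0)$ of positive measure. After rescaling, Theorem \ref{thm:osc} gives $\partial_eu(x_0)<m_0$, a contradiction. Thus the set $\{\partial_eu=m_0\}$ is both open and closed in $\Omega$.
\end{proof}

\begin{rem*}
If $K$ is bounded, then \eqref{eq:omega} gives $\omega\ge c\delta$. In this case Theorem \ref{thm:osc} is the classical oscillation lemma of De Giorgi for $\partial_eu$.
\end{rem*}

\appendix

\section{Failure of the strong maximum principle}\label{app:smp}

Here we prove Theorem \ref{thm:smp}(ii). It is enough to consider $n=2$. For larger $n$ one adds $\frac12(\xi_3^2+\dots+\xi_n^2)$ to $F$ and takes $u$ independent of $x_3,\dots,x_n$.

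\begin{proof}[Proof of Theorem \ref{thm:smp}\textup{(ii)}]
\textbf{Step 1:} We define the integrand. For $s\neq0$, let
\[
\kappa(s):=K\big(\min(\sqrt{|s|},1)\big)\ge1.
\]
By \eqref{eq:slow} we have $\kappa(s)\le C|s|^{-1/2}$ for $0<|s|\le1$. We may therefore set
\[
\sigma(s):=\int_0^s\kappa(y)\,dy\quad\text{and}\quad F(\xi):=\frac12\xi_1^2+\int_0^{\xi_2}\sigma(s)\,ds.
\]
Then $F$ is $C^1$, has quadratic growth and satisfies the lower bound in \eqref{eq:elliptic} with $\lambda=1$. The function $\sigma$ is odd and concave on $[0,\infty)$. For $t\in(0,1]$ we have
\[
\sigma(t)\le\int_0^{t^2}\kappa(y)\,dy+tK(t)\le CtK(t).
\]
If $|\xi-\zeta|\ge t$, it follows that
\[
|\sigma(\xi_2)-\sigma(\zeta_2)|\le2\sigma(|\xi-\zeta|)\le2\frac{\sigma(t)}t|\xi-\zeta|\le CK(t)|\xi-\zeta|.
\]
Thus $F$ is $CK$-elliptic in $\R^2$. The equation under consideration is
\begin{equation}\label{eq:ex}
\partial_{11}u+\partial_2\big(\sigma(\partial_2u)\big)=0.
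\end{equation}
Since $DF$ is strictly monotone, weak sub- and supersolutions in $W^{1,2}$ obey the comparison principle.

\textbf{Step 2:} We construct barriers. Let
\[
P(s):=\int_0^sy\kappa(y)\,dy\ge\frac12s^2\kappa(s).
\]
Because \eqref{eq:osgood} fails,
\[
a:=\int_0^1\frac{ds}{\sqrt{2P(s)}}\le\int_0^1\frac{ds}{s\sqrt{K(\sqrt s)}}=2\int_0^1\frac{dt}{t\sqrt{K(t)}}<\infty.
\]
Define $\phi:[-1,a]\to[0,1]$ by $\phi=0$ on $[-1,0]$ and
\[
\int_0^{\phi(x_1)}\frac{ds}{\sqrt{2P(s)}}=x_1\quad\text{for }x_1\in(0,a].
\]
Then $\phi(a)=1$ and $\phi'=\sqrt{2P(\phi)}$. Hence $\phi\in C^{1,1}$, and $\phi''=\phi\kappa(\phi)$ almost everywhere in $(0,a)$.

In the rectangle $Q:=(-1,a)\times(-1,1)$, consider
\[
W(x):=\phi(x_1)\Big(1-\frac{x_2^2}2\Big).
\]
It vanishes for $x_1\le0$. For $x_1>0$ we have almost everywhere
\[
\partial_{11}W+\partial_2\big(\sigma(\partial_2W)\big)\le\phi\kappa(\phi)-\phi\kappa(\phi x_2)\le0.
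\]
As $\partial_1W$ is Lipschitz and $\sigma(\partial_2W)$ is absolutely continuous in $x_2$, the function $W$ is a weak supersolution to \eqref{eq:ex}.

Next, let
\[
g(x_2):=\int_{|x_2|}^1\sigma^{-1}(s)\,ds\quad\text{and}\quad\beta(x_1):=\frac{(a+1)^2-(x_1+1)^2}2.
\]
Then $0\le g\le1/2$ and $\sigma(g'(x_2))=-x_2$. Thus $g$ is a supersolution and $g-\beta$ is a solution to \eqref{eq:ex}. The Lipschitz functions
\[
\underline u:=(g-\beta)_+\quad\text{and}\quad\overline u:=\min(g,W)
\]
agree on $\partial Q$. Indeed, both equal $g$ on the side $\{x_1=a\}$, and both vanish on the other three sides.

\textbf{Step 3:} Let $u$ minimize $\int_QF(Du)\dx$ in $\underline u+W_0^{1,2}(Q)$. Comparison with $0$, $g-\beta$, $g$ and $W$ gives
\[
\underline u\le u\le\overline u\quad\text{in }Q.
\]
For $z\in\R^2$, we have $u(x+z)-u(x)\le\overline u(x+z)-\underline u(x)$ in $Q\cap(Q-z)$. The right-hand side is at most $C|z|$ on the boundary of this set. The comparison principle therefore shows that $u(\cdot+z)\le u+C|z|$, so $u$ is Lipschitz.

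Similarly, for small $h>0$ we have $\overline u(x)\le\underline u(x+he_1)$ on the boundary of $(-1,a-h)\times(-1,1)$. Hence $u\le u(\cdot+he_1)$ in this rectangle, and so $\partial_1u\ge0$ in $Q$.

Finally, $0\le u\le W$ implies that $u=0$ for $x_1\le0$, whereas $u(a,0)=g(0)>0$. Thus $\partial_1u$ vanishes in $(-1,0)\times(-1,1)$ but not identically.
\end{proof}

\section{An integrand that degenerates everywhere}\label{app:example}

We use a classical property of lacunary series \cite[Chapter V, \S8]{Z}: if $\sum_jc_j^2\le2$, then the mean value of $\exp\big(\sum_jc_j\cos(2^js)\big)$ over $(0,2\pi)$ is bounded by an absolute constant.

\begin{prop}
Let
\[
\gamma(s):=\sum_{j=1}^\infty\frac{\cos(2^js)}j\quad\text{and}\quad F(\xi):=\sum_{i=1}^n\Phi(\xi_i),\quad\text{where }\Phi''=e^{\gamma}.
\]
Then $F$ is $K$-elliptic in $\R^n$ with $K(t)=C(n)\log^2(e/t)$. In every non-empty open set, the eigenvalues of $D^2F$ are neither essentially bounded above nor essentially bounded away from zero.
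\end{prop}

\begin{proof}
For an integer $J\ge1$, let $\gamma_J$ be the sum of the terms with $j<J$. Then $|\gamma_J|\le1+\log J$ and $|\gamma_J'|\le2^J$. The remainder $\gamma-\gamma_J$ has period $2\pi2^{-J}$ and mean value zero.

Given $t\in(0,1]$, let $J$ be the smallest integer with $2\pi2^{-J}\le t/\sqrt n$, so that $J\le C(n)\log(e/t)$. By the quoted property, the mean values of $e^{\gamma}$ and $e^{-\gamma}$ over any interval of length at least $t/\sqrt n$ are at most $CJ$. By the Cauchy--Schwarz inequality, the mean value of $e^\gamma$ over such an interval is also at least $1/(CJ)$.

Let $|\xi-\zeta|\ge t$. Each interval between $\xi_i$ and $\zeta_i$ is contained in an interval of length $|\xi-\zeta|$, and one of them has length at least $|\xi-\zeta|/\sqrt n$. Hence \eqref{eq:elliptic} holds with $\Lambda=1/\lambda=C(n)J$.

For the second claim, let $i\in\mathbb Z$ and let $N\ge1$ be an integer. If $s_0=2\pi i2^{-N}$, then $\cos(2^js_0)=1$ for all $j\ge N$. If $s_0=2\pi(i+\frac13)2^{-N}$, then $\cos(2^js_0)=-\frac12$ for all $j\ge N$. The mean value of $\gamma$ over $(s_0,s_0+2\pi2^{-J})$ differs from $\gamma_J(s_0)$ by at most $2\pi$. As $J\to\infty$, it therefore tends to $+\infty$ in the first case and to $-\infty$ in the second. Points of both kinds are dense, so $\gamma$ is essentially unbounded from above and from below in every interval.
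\end{proof}

\end{document}
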